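\documentclass[12pt]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{cor}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{rk}[subsubsection]{Remark}
\newtheorem{ex}[subsubsection]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\MF}{\mathcal{S}}
\newcommand{\XX}{\mathcal{X}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\lcm}{lcm}
\DeclareMathOperator{\mult}{mult}

\begin{document}

\title[Vanishing cycles on the Hilbert scheme]{Universality of the vanishing cycles on the Hilbert scheme of points on~$\C^3$}
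\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 14C05, 14N35, 32S40; Secondary 14E18, 32S35, 32S55.}
\keywords{Hilbert scheme, Behrend function, vanishing cycles, motivic Milnor fibre, monodromy.}

\begin{abstract}
We show that the Donaldson--Thomas sheaves on the Hilbert schemes of points on affine three-space are universal up to Tate twists. Modulo $\LL-1$, the motivic Milnor fibre of every hypersurface singularity, with its monodromy, is that of the superpotential at some point of one of these Hilbert schemes. It follows that their Behrend functions take every integer value, that every root of unity is a local monodromy eigenvalue, and that every simple Hodge structure coming from a smooth projective variety occurs, up to a twist, in a stalk. We also find the complete list of local monodromy zeta functions.
\end{abstract}

\maketitle

\section*{Introduction}

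Write $(\C^3)^{[m]}$ for the Hilbert scheme of ideals of colength $m$ in $\C[x,y,z]$. It is the degeneracy locus of a regular function $f_m$ on a smooth variety $M_m$, induced by the cubic form
\[ f(X,Y,Z)=\Tr([X,Y]Z) \]
on triples of $m\times m$ matrices. The vanishing cycles of $f_m$ form a mixed Hodge module $\Phi_m$ on the Hilbert scheme, introduced by Dimca and Szendr\H oi~\cite{DS}. Its pointwise Euler characteristic is the Behrend function $\nu_m$ of~\cite{B}, whose integral is the Donaldson--Thomas invariant.

For $m=4$, the module $\Phi_m$ is described completely in~\cite{DS}. It is governed by a single hypersurface singularity, the Pfaffian; its monodromy is unipotent and its stalks are of Tate type. The global invariants remain just as simple for all $m$. The E-polynomials are given by a product formula~\cite{BBS}, and the hypercohomology of $\Phi_m$ is pure of Tate type~\cite{Da}.

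Much less is known about the local structure of $\Phi_m$. The function $\nu_m$ equals $(-1)^m$ at monomial ideals~\cite{BF}, and it was long expected to be constant; see \cite[Conjecture A]{R}. Jelisiejew, Kool and Schmiermann~\cite{JKS}, building on~\cite{GGGL}, disproved this by finding a point at which it has the opposite sign. Recently Jiang~\cite{Ji} applied the Denef--Loeser trace formula at points where the monodromy has order at most four, and obtained the values $2$ and $3$. This leaves open which values $\nu_m$ can take and, more generally, which monodromies and Hodge structures occur in the stalks of $\Phi_m$.

This paper answers these questions for all $m$ taken together, up to Tate twists. Denote by $\MF_{h,b}$ the motivic Milnor fibre of a function $h$ at a point $b$, and by $\LL$ the class of the affine line. We prove in Theorem~\ref{thm_main} that for \emph{any} hypersurface singularity $(h,b)$, isolated or not and in any number of variables, and for all large $m$, there is an ideal $I$ of colength $m$ with
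\[ \MF_{f_m,[I]}\equiv \MF_{h,b} \pmod{\LL-1} \]
in the Grothendieck ring of varieties with monodromy. Thus, modulo $\LL-1$, the stalks of the modules $\Phi_m$ satisfy no constraint beyond those which hold for all vanishing cycles. We deduce the following.
\begin{itemize}
\item The local monodromy zeta functions on the schemes $(\C^3)^{[m]}$ are exactly the finite products $\prod_{k\geq 2}(1-t^k)^{a_k}$ with $a_k\in\Z$ and $a_2\in\{0,1\}$. In particular, every root of unity is a monodromy eigenvalue (Theorem~\ref{thm_zeta}).
\item Every integer, including zero, is a value of $\nu_m$ for all large $m$ (Corollary~\ref{cor_behrend}).
\item Every simple Hodge structure in the cohomology of a smooth projective variety occurs, up to a Tate twist, in a stalk of $\Phi_m$ for all large $m$ (Theorem~\ref{thm_hodge}).
\end{itemize}
These statements are in the spirit of Vakil's Murphy's law~\cite{V}, which Jelisiejew~\cite{Je} proved, up to retraction, for Hilbert schemes of points on $\C^{16}$. Our method is different, in that we never compute a local ring of the Hilbert scheme. At a weighted homogeneous ideal, the Milnor fibre modulo $\LL-1$ only sees the deformations which lower the degree. The moduli of the ideal as a graded object therefore act as constants, and we use them to store the coefficients of~$h$.

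Section~\ref{sec_mot} contains background on motivic Milnor fibres and the localization statement just mentioned. In Section~\ref{sec_mod}, we build a graded $\C[x,y,z]$-module out of a hypersurface singularity and compute its Milnor fibre. In Section~\ref{sec_hilb}, we pass from modules to ideals, and prove the main theorem and its consequences.

\section{Motivic Milnor fibres, torus actions and graded modules}
\label{sec_mot}

\subsection{The Grothendieck ring modulo $\LL-1$}

Let $\hat\mu=\varprojlim\mu_d$. We consider quasi-projective complex varieties with an action of $\hat\mu$ which factors through some $\mu_d$. Their Grothendieck ring \cite[2.9, 3.1]{DL} is defined by the scissor relations, together with the relation $[B\times\C^k]=\LL^k[B]$ for any action on $B\times\C^k$ lifting the action on $B$. Denote by $\VV$ the quotient of this ring by the ideal $(\LL-1)$. \emph{All classes below are taken in $\VV$.}

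If $B'\to B$ is equivariant and is a Zariski locally trivial bundle of affine spaces, then $[B']=[B]$, since $B$ has an invariant stratification over which the bundle is trivial. We need two further standard rules.

\begin{lem}\label{lem_torus}
Let a torus $T$ act on an affine variety $B$, commuting with the action of $\hat\mu$. Then $[B]=[B^T]$.
\end{lem}
\begin{proof}
Embed $B$ as a closed subvariety of a representation of $T\times\mu_d$ with a basis of eigenvectors, and stratify it by the set of non-zero coordinates. A stratum is a subvariety of some $(\C^*)^k$, on which $T\times\mu_d$ acts by translations. Either it lies in $B^T$, or it is disjoint from $B^T$ and stable under a one-dimensional subtorus of $(\C^*)^k$. Such a subtorus is a direct factor. So in the second case the stratum is an equivariant product $\C^*\times B'$, and its class is $(\LL-1)[B']=0$.
\end{proof}

A function $g$ on a $\C^*$-variety has \emph{weight} $d$ if $g(t\cdot b)=t^dg(b)$. For $d>0$, the level set $\{g=1\}$ always carries the action of $\mu_d\subset\C^*$. The next lemma is a form of the dimensional reduction used in~\cite{BBS}.

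\begin{lem}\label{lem_linear}
Let $B$ be an affine $\C^*$-variety and $W$ a representation of $\C^*$. Suppose that the function
\[ g(b,w)=g_0(b)+\langle\sigma(b),w\rangle \]
on $B\times W$ has weight $d>0$, and that $\sigma\colon B\to W^*$ vanishes at the fixed points of $B$. Then
\[ [\{g=1\}]=[\{b\in B : \sigma(b)=0,\ g_0(b)=1\}]. \]
\end{lem}
\begin{proof}
The part of $\{g=1\}$ over $\{\sigma=0\}$ is the product of $W$ and the variety on the right. The rest is a bundle of affine hyperplanes over $\{\sigma\neq0\}$, so its class is $[B]-[\{\sigma=0\}]$. This vanishes by Lemma~\ref{lem_torus}.
\end{proof}

We refer to this operation as \emph{eliminating} the variables $w$. In all our applications, $B$ is an affine space with positive weights, and the hypothesis just says that $\sigma(0)=0$.

\subsection{Motivic Milnor fibres}

Let $h$ be a non-constant function on a smooth connected variety $B$, and let $b\in B$ with $h(b)=0$. For $d\geq1$, consider the variety of $d$-jets
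\[ \XX_d(h,b)=\{\varphi\in B(\C[\tau]/\tau^{d+1}) : \varphi(0)=b,\ h(\varphi)=\tau^d\}, \]
on which $\mu_d$ acts by rescaling $\tau$. It depends only on the Taylor polynomial of degree $d$ of $h$ in local coordinates.

Take an embedded resolution of $\{h=0\}$, with divisors $E_i$ of multiplicities $N_i$. Let $\tilde E_i$ be the standard $\mu_{N_i}$-cover of the set of points of $E_i$ which lie over $b$ and on no other divisor. Denef and Loeser express $[\XX_d(h,b)]$ and the motivic Milnor fibre $\MF_{h,b}$ in terms of the resolution \cite[Theorems 2.4 and 2.10, and 3.3]{DL}. Modulo $\LL-1$, their formulae read
\[ [\XX_d(h,b)]=\sum_{N_i\mid d}[\tilde E_i],\qquad \MF_{h,b}=\sum_i[\tilde E_i]. \]
Hence
\begin{equation}\label{eq_DL}
\MF_{h,b}=[\XX_d(h,b)]\quad\text{for all sufficiently divisible } d.
\end{equation}
In particular, $\MF_{h,b}$ does not change when $h$ is pulled back along a smooth morphism.

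Let $F_{h,b}$ be the topological Milnor fibre. By \cite[Theorem 3.5.5]{DL2}, the compactly supported Hodge realization of the motivic Milnor fibre is
\begin{equation}\label{eq_real}
\sum_k(-1)^k[H^k(F_{h,b},\Q)],
\end{equation}
with $\hat\mu$ acting through the semisimple part of the monodromy. So the class $\MF_{h,b}\in\VV$ determines \eqref{eq_real} once every Hodge structure is identified with its Tate twists. It determines in particular the Euler characteristic of $F_{h,b}$ and the zeta function of the monodromy.

For positive weights, the following is the familiar comparison of the local and the global Milnor fibre. It is essential for us that weights of any sign are allowed.

\begin{prop}\label{prop_pos}
Let $W=\bigoplus_{i\in\Z}W_i$ be a representation of $\C^*$, and let $W_+=\bigoplus_{i>0}W_i$. If $g$ is a non-zero polynomial on $W$ of weight $d>0$, then
\[ \MF_{g,0}=[\{w\in W_+ : g(w)=1\}]. \]
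\end{prop}
\begin{proof}
Choose $k$ such that $\MF_{g,0}=[\XX_{kd}(g,0)]$. Let $t\in\C^*$ act on jets by
\[ \varphi(\tau)\longmapsto t^k\cdot\varphi(t^{-1}\tau). \]
This preserves $\XX_{kd}(g,0)$ and commutes with $\mu_{kd}$. The fixed jets are those of the form $\varphi=\sum_{i=1}^d w_i\tau^{ki}$ with $w_i\in W_i$, and for these $g(\varphi)=g(\sum w_i)\tau^{kd}$. So the fixed locus is the level set $\{g=1\}$ in $W_1\oplus\dots\oplus W_d$, with $\zeta\in\mu_{kd}$ acting as $\zeta^k\in\mu_d$. Since $g|_{W_+}$ does not involve the coordinates of weight greater than $d$, the result follows from Lemma~\ref{lem_torus}.
\end{proof}

\subsection{Bigraded modules}\label{sec_bigr}

Fix an integer $d\geq2$, and put $n=d-1$. Give $R=\C[x,y,z]$ the bigrading
\[ |x|=(0,1),\qquad |y|=(1,0),\qquad |z|=(-1,n). \]
We call the first entry the \emph{position} and the second the \emph{degree}. Note that $|xyz|=(0,d)$ and $|yz|=|x^n|$.

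Let $V$ be a finite-dimensional bigraded $R$-module. The commuting triple $(x,y,z)\in\End(V)^3$ is a critical point of $f=\Tr([X,Y]Z)$. Define
\[ W(V)\subset\End(V)^3 \]
to be the affine space of triples $(X,Y,Z)$ such that $X-x$, $Y-y$, $Z-z$ change the position by $0$, $1$, $-1$ respectively, and have all their homogeneous components of degree strictly less than $1$, $0$, $n$ respectively. A component whose degree falls short of this bound by $w$ is given weight $w$. With $(x,y,z)$ as origin, $W(V)$ is thus a representation of $\C^*$ with positive weights. On it, $f$ has weight $d$ and has no linear term. Let
\[ F(V)=\{f=1\}\subset W(V). \]
Shifting the bigrading of $V$ has no effect on $F(V)$.

\begin{cor}\label{cor_F}
If $\dim V\geq2$, then the motivic Milnor fibre of $f\colon\End(V)^3\to\C$ at $(x,y,z)$ is $[F(V)]$.
\end{cor}
\begin{proof}
For $(s,t)\in(\C^*)^2$, let $\theta$ act by $s^pt^e$ on the part of $V$ of bidegree $(p,e)$. The action
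\[ (X,Y,Z)\longmapsto(t\,\theta^{-1}X\theta,\ s\,\theta^{-1}Y\theta,\ s^{-1}t^n\,\theta^{-1}Z\theta) \]
fixes $(x,y,z)$ and multiplies $f$ by $t^d$. Apply Proposition~\ref{prop_pos} to the action of $t$, and then Lemma~\ref{lem_torus} to the action of $s$.
\end{proof}

\section{A module attached to a hypersurface singularity}
\label{sec_mod}

Throughout this section, $d\geq2$ and $n=d-1$ are as above, and
\[ h=\sum_{2\leq|\beta|\leq d}h_\beta t^\beta\in\C[t_1,\dots,t_r] \]
is a non-zero polynomial. We construct a bigraded module $K$ with $[F(K)]=[\XX_d(h,0)]$.

\subsection{An algebra with a linear form}

Let
\[ A=\C[s_1,\dots,s_r]/(s_1,\dots,s_r)^{d+1}, \]
and let $A'\subset A$ be the span of $1,s_1,\dots,s_r$. Define $\lambda\colon A\to\C$ by $\lambda(A')=0$ and $\lambda(s^\beta)=h_\beta\,\beta!/|\beta|!$ for $|\beta|\geq2$. By the multinomial theorem,
\begin{equation}\label{eq_lambda}
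\lambda\Big(\big(1-\textstyle\sum_i t_is_i\big)^{-1}\Big)=h(t_1,\dots,t_r).
\end{equation}
Put $U=A/A'$, and regard $\lambda$ also as a non-zero linear form on $U$. Let $\alpha\colon A\to U$ be the projection, and define $\gamma\colon U\to A$ by $\gamma(u)=\lambda(u)\cdot1$. For $a\in A$, acting on $A$ by multiplication, the endomorphism $\alpha a\gamma$ of $U$ is $u\mapsto\lambda(u)\alpha(a)$. Therefore
\begin{equation}\label{eq_ag}
\Tr(\alpha a\gamma)=\lambda(a),\qquad\text{and}\qquad \alpha a\gamma=0\iff a\in A'.
\end{equation}
In particular, $\alpha\gamma=0$.

\subsection{Construction of the module}

We first realize $A$ as the endomorphism algebra of a $\Z^2$-graded $\C[y,z]$-module. This uses two known devices: algebras are endomorphism algebras of configurations of subspaces~\cite{Br}, and such configurations can be placed along an antidiagonal of $\Z^2$; see for instance \cite[Section 8]{BL}.

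In $E=A\oplus A$, consider the subspaces $E_0=A\oplus0$ and $E_1=0\oplus A$, the diagonal $E_2$, and the graphs $E_3,\dots,E_{r+2}$ of multiplication by $s_1,\dots,s_r$. For $i\leq r+2$ and $j\leq0$, put
\[ N_{i,j}=E\quad\text{if } i+j>0,\qquad N_{i,j}=E_i\quad\text{if } i+j=0, \]
and put $N_{i,j}=0$ for all other $(i,j)$. Let $y\colon N_{i,j}\to N_{i+1,j}$ and $z\colon N_{i,j}\to N_{i,j+1}$ be the inclusions whenever source and target are both non-zero. These maps commute, so $N=\bigoplus N_{i,j}$ is a $\C[y,z]$-module.

\begin{lem}\label{lem_end}
The algebra of endomorphisms of the module $N$ which preserve each $N_{i,j}$ is $A$. It acts on $N_{0,0}=A$ by multiplication.
\end{lem}
\begin{proof}
Every $N_{i,j}$ maps injectively to $N_{r+2,0}=E$. So these endomorphisms are the linear maps of $E$ preserving all the $E_i$. Preserving $E_0,E_1,E_2$ means having the form $a\oplus a$ with $a\in\End_\C(A)$. The remaining conditions say that $a$ commutes with the $s_i$, that is, $a\in A$.
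\end{proof}

Now set
\[ K=K'\oplus K'',\qquad K'=U\otimes\C[x]/(x^{2n}),\qquad K''=N\otimes\C[x]/(x^n), \]
where $Ux^k$ has bidegree $(0,k)$ and $N_{i,j}x^k$ has bidegree $(1+i-j,\ nj+k)$. The parts of $K$ in positions $0$ and $1$ are
\[ K_0=K',\qquad K_1=N_{0,0}\otimes\C[x]/(x^n)=A[x]/(x^n). \]
Let $x$ act by multiplication. Let $y$ and $z$ act on $K''$ as they do on $N$, except that $z$ no longer kills $K_1$, and define, for $u\in U$ and $a\in N_{0,0}$,
\[ y(ux^k)=\gamma(u)x^k\in K_1,\qquad z(ux^k)=0,\qquad z(ax^k)=\alpha(a)x^{k+n}\in K_0. \]
These maps commute with $x$. On $K_0$ we have $yz=0$ and $zy=\alpha\gamma x^n=0$. On $K_1$ we have $zy=0$ and $yz=\gamma\alpha x^n=0$. In higher positions, $yz=zy$ because this holds in $N$. So $K$ is a bigraded $R$-module.

\subsection{The Milnor fibre of the module}

\begin{thm}\label{thm_module}
We have $[F(K)]=[\XX_d(h,0)]$.
\end{thm}
\begin{proof}
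For $(X,Y,Z)\in W(K)$, let $X_0$ and $X_1$ be the restrictions of $X$ to $K_0$ and $K_1$. Let $Y'\colon K_0\to K_1$ and $Z'\colon K_1\to K_0$ be the restrictions of $Y$ and $Z$, and let $X'',Y'',Z''$ be the blocks mapping $K''$ to itself. Then $f=f'+f''$, where
\[ f'=\Tr\big((X_1Y'-Y'X_0)Z'\big),\qquad f''=\Tr([X'',Y'']Z''). \]
We simplify $F(K)$ in five steps. All the changes of coordinates below are $\C^*$-equivariant.

\medskip
\noindent\emph{Step 1: the triple on $K''$ can be assumed to commute.}
Call $j$ the level of $N_{i,j}x^k$. Let $X^{(e)}$, $Y^{(e)}$, $Z^{(e)}$ be the components of $X''$, $Y''$, $Z''$ which change the level by $-e$, $-e$, $1-e$ respectively. An entry of one of these which sends a multiple of $x^k$ to a multiple of $x^{k'}$ has weight
\[ ne+k-k'+1\ \text{ for } X^{(e)},\qquad ne+k-k'\ \text{ for } Y^{(e)}\text{ and }Z^{(e)}. \]
Since $|k-k'|<n$, the components with $e<0$ vanish on $W(K)$, and those with $e>0$ are arbitrary. Only terms preserving the level contribute to the trace, so
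\[ f''=\Tr\big([X^{(0)},Y^{(0)}]Z^{(1)}+[Y^{(0)},Z^{(0)}]X^{(1)}+[Z^{(0)},X^{(0)}]Y^{(1)}\big). \]
As $K_1$ lies in level $0$, the map $X_1$ is the restriction of $X^{(0)}$, and $f'$ involves no component with $e>0$. Eliminate $X^{(1)},Y^{(1)},Z^{(1)}$ by Lemma~\ref{lem_linear}, and discard the components with $e\geq2$, which do not occur in $f$. We are left with the equation $f'=1$ and the condition that $X^{(0)},Y^{(0)},Z^{(0)}$ commute.

\medskip
\noindent\emph{Step 2: companion form.}
Let $G''$ be the group of linear automorphisms of $K''$ which send $vx^k$, for $v\in N_{i,j}$, into $vx^k+\sum_{k'<k}N_{i,j}x^{k'}$. Given a commuting triple as in Step~1, define $g\in G''$ by
\[ g(vx^k)=(X^{(0)})^kv,\qquad 0\leq k<n. \]
This is the only element of $G''$ for which $g^{-1}X^{(0)}g$ is a block companion matrix, that is, multiplication by $x$ modulo a polynomial
\[ P=x^n+P_1x^{n-1}+\dots+P_n. \]
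Here the $P_l$ are linear maps of $N$ preserving each $N_{i,j}$. By the weights computed in Step~1, $Y^{(0)}v=yv$ and $Z^{(0)}v=zv$ for $v\in Nx^0$, where $y$ and $z$ denote the operators of $N$. Since $Y^{(0)}$ and $Z^{(0)}$ commute with $X^{(0)}$, it follows that
\[ g^{-1}Y^{(0)}g=y\otimes1,\qquad g^{-1}Z^{(0)}g=z\otimes1. \]
These commute with the companion matrix exactly when every $P_l$ commutes with $y$ and $z$. By Lemma~\ref{lem_end}, this means that $P\in A[x]$. Conversely, any $g\in G''$ and any monic $P\in A[x]$ of degree $n$ give a commuting triple of the required shape. So the variety of these triples is $G''\times A^n$.

In the same way, $X_0$ is conjugate, by a unique element of the analogous group $G'$ for $K'$, to the companion matrix given by
\[ ux^k\mapsto ux^{k+1}\quad(k<2n-1),\qquad ux^{2n-1}\mapsto-\sum_{i=1}^{2n}(Q_iu)x^{2n-i}, \]
with arbitrary $Q_i\in\End(U)$. Put $Q_0=1$.

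The group $G'\times G''$ is an affine space, and conjugation by it preserves $f'$ and the affine spaces in which $Y'$ and $Z'$ vary. We may therefore drop this factor. What remains is the equation $f'=1$ in the variables $P_l,Q_i,Y',Z'$, where $X_0$ is the matrix above and $X_1$ is multiplication by $x$ on $K_1=A[x]/(P)$. Elements of $K_1$ are represented by polynomials of degree less than $n$. The variables $P_l$ and $Q_i$ have weights $l$ and $i$.

\medskip
\noindent\emph{Step 3: elimination of $Z'$ and $Y'$.}
Let $D=X_1Y'-Y'X_0$. Denote by $Y_k,D_k\in\Hom(U,K_1)$ the restrictions of $Y'$ and $D$ to $Ux^k$, and write $D_k=\sum_{j<n}D_{k,j}x^j$. The only condition on $Y'$ is that $Y_k-x^k\gamma$ has degree less than $k$; in particular $Y_0=\gamma$. The map $Z'$ is the sum of $z$ and of arbitrary maps $Z_{j,k}\colon Ax^j\to Ux^k$ for $k<j+n$. Hence
\[ f'=\sum_{k=n}^{2n-1}\Tr(\alpha D_{k,k-n})+\sum_{k<j+n}\Tr(D_{k,j}Z_{j,k}). \]
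Eliminating the $Z_{j,k}$ removes the second sum and imposes the conditions
\begin{equation}\label{eq_deg}
\deg D_k\leq k-n.
\end{equation}
For $k=2n-1$ this is no condition. For $k\leq2n-2$ we have $D_k=xY_k-Y_{k+1}$, so that
\[ Y_k=x^k\gamma-\sum_{l<k}x^{k-1-l}D_l\qquad(0\leq k\leq 2n-1). \]
Thus the maps $Y'$ satisfying \eqref{eq_deg} are parametrized by the vector space of all $D_0,\dots,D_{2n-2}$ satisfying \eqref{eq_deg}. The last component of $D$ is
\[ D_{2n-1}=xY_{2n-1}+\sum_{i=1}^{2n}Y_{2n-i}Q_i
=\sum_{i=0}^{2n}x^{2n-i}\gamma Q_i-\sum_{l=0}^{2n-2}\ \sum_{i=0}^{2n-1-l}x^{2n-1-l-i}D_lQ_i. \]
By \eqref{eq_deg}, the term $(l,i)$ of the double sum has degree at most $n-1-i$, and needs no reduction modulo $P$. So the coefficient of $x^{n-1}$ in the double sum is $\sum_{l=n}^{2n-2}D_{l,l-n}$. This cancels the terms of $f'$ with $k\leq2n-2$.

Let $c_k\in A$ be the coefficient of $x^{n-1}$ in the remainder of $x^{n-1+k}$ modulo $P$. Then $c_k=0$ for $-n<k<0$, $c_0=1$, and $c_k+P_1c_{k-1}+\dots+P_nc_{k-n}=0$ for $k\geq1$. In other words,
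\begin{equation}\label{eq_c}
\sum_{k\geq0}c_k\tau^k=(1+P_1\tau+\dots+P_n\tau^n)^{-1}.
\end{equation}
Since $2n-i=(n-1)+(d-i)$, we obtain
\[ f'=\sum_{i=0}^{d}\Tr(\alpha c_{d-i}\gamma Q_i). \]
This does not involve $D_0,\dots,D_{2n-2}$, which we discard.

\medskip
\noindent\emph{Step 4: elimination of the $Q_i$.}
The function $f'$ is affine linear in $Q_1,\dots,Q_{2n}$, and the coefficient of $Q_d$ is $\alpha\gamma=0$. Eliminating these variables and using \eqref{eq_ag}, we arrive at the conditions
\[ c_1,\dots,c_n\in A',\qquad \lambda(c_d)=1. \]
By \eqref{eq_c}, we may use $c_1,\dots,c_n$ as coordinates in place of $P_1,\dots,P_n$. Put $\rho=1+c_1\tau+\dots+c_n\tau^n$. Inverting \eqref{eq_c} gives
\[ 1+P_1\tau+\dots+P_n\tau^n\equiv\rho^{-1}-c_d\tau^d\pmod{\tau^{d+1}}. \]
Since $n<d$, it follows that $c_d$ is the coefficient of $\tau^d$ in $\rho^{-1}$. So $[F(K)]$ is the class of the variety of those $(c_1,\dots,c_n)\in(A')^n$ for which the coefficient of $\tau^d$ in $\lambda(\rho^{-1})$ is $1$.

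\medskip
\noindent\emph{Step 5: jets.}
As the coefficients of $\rho$ lie in $A'$, there are unique series $q\in1+\tau\C[[\tau]]$ and $\varphi_1,\dots,\varphi_r\in\tau\C[[\tau]]$ with
\[ \rho=q^{-1}\big(1-\textstyle\sum_i\varphi_is_i\big). \]
Their coefficients of $\tau,\dots,\tau^n$ form a system of coordinates on $(A')^n$. By \eqref{eq_lambda}, we have $\lambda(\rho^{-1})=q\cdot h(\varphi)$. Write $q=\sum q_k\tau^k$ and $h(\varphi)=\sum h_k(\varphi)\tau^k$. Since $h$ has no terms of degree less than two, $h_0(\varphi)=0$, and $h_1(\varphi),\dots,h_d(\varphi)$ depend only on $\varphi$ modulo $\tau^d$. Our equation becomes
\[ h_d(\varphi)+q_1h_{d-1}(\varphi)+\dots+q_nh_1(\varphi)=1. \]
Eliminating $q_1,\dots,q_n$ leaves the condition $h(\varphi)\equiv\tau^d$ modulo $\tau^{d+1}$ on the jet $\varphi$ modulo $\tau^d$. The product of the resulting variety with $\C^r$ is $\XX_d(h,0)$, and the proof is complete.
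\end{proof}

\section{The Hilbert scheme of points on affine three-space}
\label{sec_hilb}

\subsection{The superpotential}

We recall the description in \cite[Proposition 3.1.1]{DS}, which goes back to \cite{Sz, Se}. Let $U_m\subset\End(\C^m)^3\times\C^m$ be the open set of triples of matrices with a cyclic vector. The group $GL_m$ acts freely on $U_m$, and the quotient $M_m$ is smooth of dimension $2m^2+m$. The function $f$ descends to $f_m\colon M_m\to\C$, and
\[ (\C^3)^{[m]}=\{df_m=0\}\subset M_m \]
as schemes. Up to a Tate twist, $\Phi_m$ is the mixed Hodge module of vanishing cycles $\varphi_{f_m}\Q^H_{M_m}[2m^2+m]$. Its stalk at an ideal $I$ is thus the reduced cohomology of $F_{f_m,[I]}$, up to shift and twist. By \cite[1.2]{B}, the Behrend function is
\begin{equation}\label{eq_nu}
\nu_m([I])=(-1)^m\big(1-\chi(F_{f_m,[I]})\big).
\end{equation}

The maps from $U_m$ to $M_m$ and to $\End(\C^m)^3$ are both smooth. So if $I$ is a bigraded ideal of colength $m\geq2$, then Corollary~\ref{cor_F} gives
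\begin{equation}\label{eq_ideal}
\MF_{f_m,[I]}=[F(R/I)].
\end{equation}

\subsection{From modules to ideals}

The module $K$ of Section~\ref{sec_mod} is not cyclic. We now show that this makes no difference.

\begin{prop}\label{prop_ideal}
Let $K$ be any non-zero finite-dimensional bigraded $R$-module. For all large $m$, there is a bigraded ideal $I\subset R$ of colength $m$, supported at the origin, such that $[F(R/I)]=[F(K)]$.
\end{prop}

The proof takes three lemmas. Say that a bigraded module $C$ is \emph{remote from $K$} if $\Ext^2_R(C,K)$ vanishes in bidegree $(0,-w)$ for all $w\leq d$.

\begin{lem}\label{lem_J}
For all large $m$, there is an exact sequence of bigraded modules
\[ 0\to K\to R/I\to R/J\to0, \]
after a shift of the bigrading of $K$, in which $I$ has colength $m$, the ideal $J$ is monomial, and $R/J$ is remote from $K$.
\end{lem}
\begin{proof}
For a bidegree $(p,e)$, put $\delta=np+2e$. This is a positive grading of $R$, with $\delta(x)=2$ and $\delta(y)=\delta(z)=n$. Choose homogeneous generators $v_1,\dots,v_q$ of $K$, and shift the bigrading so that their bidegrees $(p_i,e_i)$ have positive entries. Let $c$ be the largest value of $\delta$ on $K$, so that $e_i\leq c$. Put $\ell=2c+d$, and consider the monomials
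\[ g_i=x^{e_i+n\ell i}\,y^{p_i}\,(yz)^{\ell(q-i)},\qquad i=1,\dots,q. \]
Since $|yz|=|x^n|$, a further shift of $K$ by $(0,n\ell q)$ makes $|g_i|=|v_i|$ for all $i$. Then $K$ lies in the range $\delta\leq\Delta-2d$, where $\Delta=2n\ell q+c+2d$. For $i<j$, the exponent of $x$ in $g_j$ exceeds that in $g_i$ by at least $n\ell-c$. Hence
\[ \delta(\lcm(g_i,g_j))\geq2n\ell q+2(n\ell-c)>\Delta. \]

Let $J'$ be any monomial ideal of finite colength whose monomials all have $\delta>\Delta$, and put $J=(g_1,\dots,g_q)+J'$. The relations among monomial generators of an ideal are generated by those coming from pairs of generators. So $R/J$ has a free resolution whose second term is generated in the range $\delta>\Delta$. This has two consequences. First, there is a well-defined surjection $J\to K$ which sends $g_i$ to $v_i$ and $J'$ to zero; let $I$ be its kernel. Second, $\Ext^2_R(R/J,K)$ lies in the range $\delta<-2d$, so $R/J$ is remote from $K$.

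Finally, shrink $J'$ repeatedly by removing one of its monomials of least $\delta$. Each step increases the colength of $I$ by $0$ or $1$. The colength tends to infinity, because all the $g_i$ are divisible by $x$. So it takes all large values.
\end{proof}

The block decomposition in the next proof is the one underlying the integral identity of Kontsevich and Soibelman~\cite{KS} and the Behrend function identities of Joyce and Song~\cite{JS}.

\begin{lem}\label{lem_split}
Let $0\to K\to V\to C\to0$ be an exact sequence of finite-dimensional bigraded modules, with $C$ remote from $K$. Write $f_K$ and $f_C$ for the function $f$ on $W(K)$ and $W(C)$. Then $[F(V)]$ is the class of
\[ \{f_K+f_C=1\}\subset W(K)\times W(C). \]
\end{lem}
\begin{proof}
Split $V=K\oplus C$ as a bigraded vector space. A point of $W(V)$ consists of a point $\mathbf X$ of $W(K)\times W(C)$ and of off-diagonal blocks
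\[ \xi_0+\xi\in\Hom(C,K)^3,\qquad \eta\in\Hom(K,C)^3. \]
Here $\xi_0$ is the fixed block, of weight zero, which defines the extension, while $\xi=\sum_{w>0}\xi_w$ and $\eta=\sum_{w>0}\eta_w$ are decomposed by weight.

The groups $\Ext^\bullet_R(C,K)$ are computed by the Koszul complex
\[ \Hom(C,K)\xrightarrow{\ \partial\ }\Hom(C,K)^3\xrightarrow{\ \partial\ }\Hom(C,K)^3\xrightarrow{\ \partial\ }\Hom(C,K), \]
whose differentials are built from commutators with $x,y,z$. We use only its part of position zero, in which weight $w$ corresponds to bidegree $(0,-w)$. The trace pairing makes the weight $w$ part of the analogous complex for $(K,C)$ dual to the weight $d-w$ part of this one. So the hypothesis implies that every cocycle $\eta_w$ with $w>0$ is a coboundary. Expanding the trace, we get
\[ f=f_K+f_C+\langle\eta,\partial_{\mathbf X}(\xi_0+\xi)\rangle, \]
where $\partial_{\mathbf X}$ is the middle differential formed with $\mathbf X$ in place of $x,y,z$.

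For each $w>0$, choose a complement $\Sigma_w$ to the coboundaries in the space of all $\eta_w$. Choose also a complement $\Gamma_w$ to $\ker\partial$ in the weight $w$ part of $\Hom(K,C)$. Put $\Gamma=\bigoplus\Gamma_w$, and let $W'\subset W(V)$ be defined by $\eta_w\in\Sigma_w$ for all $w$. Conjugation by $1+g$, for $g\in\Gamma$, gives an equivariant map
\[ \Gamma\times W'\to W(V) \]
which preserves $f$. Its differential at the origin is bijective, since the $\eta$-component of the image of $g$ is $\pm\partial g$. All weights are positive, so the map is an isomorphism. We may therefore replace $W(V)$ by $W'$.

Now eliminate $\xi$ by Lemma~\ref{lem_linear}. The variables $\xi_w$ with $w\geq d$ do not occur in $f$. For $0<w<d$, the coefficient of $\xi_{d-w}$ is the linear form $\langle\eta_w,\partial(-)\rangle$ plus terms which are linear in the $\eta_{w'}$ with $w'<w$. This linear form is zero exactly when $\eta_w$ is a cocycle, and for $\eta_w\in\Sigma_w$ that means $\eta_w=0$. By induction on $w$, the equations imposed are thus $\eta_1=\dots=\eta_{d-1}=0$. On this locus, for reasons of weight,
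\[ \langle\eta,\partial_{\mathbf X}\xi_0\rangle=\langle\eta_d,\partial\xi_0\rangle, \]
and this vanishes because $\xi_0$ is a cocycle. We are left with $\{f_K+f_C=1\}$ times the vector space $\bigoplus_{w\geq d}\Sigma_w$.
\end{proof}

\begin{lem}\label{lem_mon}
If $C=R/J$ for a monomial ideal $J$ of finite colength, then $[\{f_K+f_C=1\}]=[F(K)]$.
\end{lem}
\begin{proof}
Since $C$ is $\Z^3$-graded, the torus $(\C^*)^3$ acts on $W(C)$ as in the proof of Corollary~\ref{cor_F}, multiplying $f_C$ by $t_1t_2t_3$. This action extends the one which defines the weights. Let $T=\{t_1t_2t_3=1\}$ act on $W(K)\times W(C)$ through the second factor only. On the fixed subspace $W(C)^T$, the torus $(\C^*)^3$ acts by powers of the character $t_1t_2t_3$, so all the weights there are positive multiples of $d$. As $f_C$ has weight $d$ and no linear term, it vanishes on $W(C)^T$. So the $T$-fixed locus of $\{f_K+f_C=1\}$ is $F(K)\times W(C)^T$, and Lemma~\ref{lem_torus} applies.
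\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop_ideal}]
Apply Lemmas~\ref{lem_split} and~\ref{lem_mon} to the sequence of Lemma~\ref{lem_J}. The ideal $I$ is homogeneous for the positive grading $\delta$, so it is supported at the origin.
\end{proof}

\subsection{Universality}

\begin{thm}\label{thm_main}
Let $h$ be a non-constant regular function on a smooth connected complex variety, and let $b$ be a critical point of $h$ with $h(b)=0$. For all large $m$, there is a point $[I]\in(\C^3)^{[m]}$, supported at the origin, such that
\[ \MF_{f_m,[I]}=\MF_{h,b}\quad\text{in }\VV. \]
In particular, the two Milnor fibres have the same Euler characteristic and the same monodromy zeta function.
\end{thm}
\begin{proof}
Choose $d\geq2$ such that \eqref{eq_DL} holds for $h$, and such that the Taylor polynomial of degree $d$ of $h$ in local coordinates at $b$ is non-zero. Let $K$ be the module attached to this polynomial in Section~\ref{sec_mod}, and let $I$ be given by Proposition~\ref{prop_ideal}. By \eqref{eq_ideal} and Theorem~\ref{thm_module},
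\[ \MF_{f_m,[I]}=[F(R/I)]=[F(K)]=[\XX_d(h,b)]=\MF_{h,b}.\qedhere \]
\end{proof}

\subsection{Monodromy and the Behrend function}

For a Milnor fibre $F$ with monodromy $T$, the zeta function is
\[ \zeta(t)=\prod_j\det\big(1-tT\mid H^j(F,\Q)\big)^{(-1)^j}. \]
By A'Campo~\cite{AC}, it is a finite product $\prod_{k\geq1}(1-t^k)^{a_k}$ with $a_k\in\Z$, and the Lefschetz number of $T^e$ is $\sum_{k\mid e}ka_k$. In particular, $\chi(F)=\sum_kka_k$.

\begin{thm}\label{thm_zeta}
A finite product $\prod_{k\geq1}(1-t^k)^{a_k}$ with $a_k\in\Z$ is the zeta function of $f_m$ at a point of $(\C^3)^{[m]}$, for some $m\geq2$, if and only if
\[ a_1=0\quad\text{and}\quad a_2\in\{0,1\}. \]
It then occurs for all large $m$. In particular, every root of unity is an eigenvalue of the monodromy on a stalk of $\Phi_m$ for all large $m$.
\end{thm}
\begin{proof}
The conditions hold at a critical point of any function. Indeed, by \cite[Theorem 1.1]{DL} the Lefschetz number of $T^e$ is $\chi(\XX_e)$. At a critical point, $\XX_1$ is empty. The variety $\XX_2$ is the product of an affine space and a non-zero level set of the Hessian form, so its Euler characteristic is $0$ or $2$.

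Conversely, let the $a_k$ be given. By Theorem~\ref{thm_main}, it is enough to find one singularity with this zeta function. If all the $a_k$ vanish, take $h=uv$. Otherwise, make a list $h_1,\dots,h_l$ of homogeneous polynomials in disjoint sets of variables, with $a_k$ copies of $u^k$ when $a_k>0$, and $-a_k$ copies of $u^{k-2}v(u+v)$ when $a_k<0$. Put
\[ h=\sum_jh_j+\sum w_{uu'}\,uu', \]
where the second sum runs over the unordered pairs of variables $u,u'$ belonging to different members of the list, and the $w_{uu'}$ are new variables. At most one $h_j$ is quadratic, so $h$ is weighted homogeneous with positive weights. Apply Proposition~\ref{prop_pos} and eliminate the $w_{uu'}$. The equations $uu'=0$ allow only one set of variables to be non-zero, so
\[ \MF_{h,0}=\sum_j[\{h_j=1\}]. \]
If $h_j$ has degree $k$, then $\mu_k$ acts freely on $\{h_j=1\}$. The quotient is a point for $u^k$, and the complement of three points in $\PP^1$ for $u^{k-2}v(u+v)$. These contribute the factors $1-t^k$ and $(1-t^k)^{-1}$ respectively, as required.

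For the last assertion, take $\zeta(t)=(1-t^k)^2$ with $k\geq3$. Then every $k$-th root of unity is an eigenvalue on the reduced cohomology of the Milnor fibre.
\end{proof}

\begin{cor}\label{cor_behrend}
Every integer is a value of the Behrend function of $(\C^3)^{[m]}$ for all large $m$. The same holds for the Hilbert schemes of points on any smooth threefold.
\end{cor}
\begin{proof}
Every integer has the form $3a_3+4a_4$, so the first statement follows from Theorem~\ref{thm_zeta} and \eqref{eq_nu}. The ideals used are supported at one point. Near such an ideal, the Hilbert scheme of any smooth threefold is \'etale locally isomorphic to that of $\C^3$, and the Behrend function is \'etale local~\cite{B}.
\end{proof}

\begin{ex}
The choice $a_3=-1$, $a_4=1$ corresponds to the polynomial
\[ h=t_1t_2(t_1+t_2)+t_3^4+t_3(t_1t_4+t_2t_5), \]
whose Milnor fibre has Euler characteristic $-3+4=1$. The Behrend function of the Hilbert scheme vanishes at the ideals which Theorem~\ref{thm_main} attaches to it.
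\end{ex}

\subsection{Hodge structures in the stalks of $\Phi_m$}

\begin{thm}\label{thm_hodge}
Let $B$ be a smooth complex projective variety, and let $H$ be a simple summand of the Hodge structure $H^k(B,\Q)$. For all large $m$, some Tate twist of $H$ is a subquotient of the cohomology of a stalk of $\Phi_m$.
\end{thm}
\begin{proof}
Let $\mult_H\colon\VV\to\Z$ be the additive map which gives the total multiplicity of all Tate twists of $H$ in the Hodge realization, forgetting the action of $\hat\mu$. Twists of $H$ can occur in $H^j(B,\Q)$ only when $j\equiv k$ modulo $2$. So there is no cancellation, and $\mult_H[B]\neq0$. Decomposing $B$ into affine pieces, we find a closed subvariety $B_0\subset\C^l$ with $\mult_H[B_0]\neq0$.

Let $g_1,\dots,g_c\in\C[u_0,\dots,u_l]$ be the homogenizations, with respect to $u_0$, of non-zero equations defining $B_0$. Choose $e\geq2$ greater than their degrees, and put
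\[ h=u_0^e+\sum_iw_ig_i. \]
This polynomial is singular at the origin and weighted homogeneous with positive weights. Proposition~\ref{prop_pos} and Lemma~\ref{lem_linear} give $\MF_{h,0}=[\mu_e\times B_0]$. For $I$ as in Theorem~\ref{thm_main}, it follows that
\[ \mult_H(\MF_{f_m,[I]}-1)=e\cdot\mult_H[B_0]-\mult_H(1)\neq0, \]
since $\mult_H(1)$ is $0$ or $1$. By \eqref{eq_real}, a twist of $H$ occurs in the reduced cohomology of $F_{f_m,[I]}$.
\end{proof}

\begin{rk}
None of this is visible in the global invariants of $\Phi_m$. Scaling $z$ multiplies $f_m$ by a character of weight one. At a fixed point of this action, Proposition~\ref{prop_pos} with $d=1$ gives $\MF_{f_m,[I]}=0$ in $\VV$, as happens for the Pfaffian singularity of~\cite{DS}. Non-zero classes therefore occur only along non-trivial $\C^*$-orbits, which contribute nothing to the Donaldson--Thomas invariant.

Theorem~\ref{thm_main} is an equality of classes modulo $\LL-1$. It does not say that the germ of $h$ itself occurs as a local potential, and it gives no information on Jordan blocks of the monodromy. The colengths produced by the construction are large, and we have not tried to minimize them. We do not know whether the ideals can be chosen on the smoothable component.
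\end{rk}

\end{document}
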